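\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathpazo}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vz}{\mathbf{z}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{A short proof of the generalized Sylvester-Gallai theorem\\ for quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
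Suppose that $Q_1,\ldots,Q_m$ are pairwise linearly independent irreducible complex polynomials of degree at most $2$, and that every common zero of two of them is a zero of a third. Peleg and Shpilka proved that the $Q_i$ span a space of bounded dimension. We give a short proof of their theorem. It needs no classification of pairs of quadratics, no strong algebras, no induction and no earlier Sylvester-Gallai theorem.

We restrict the polynomials to a generic plane and differentiate their coefficients. A rational function on a curve must have a pole if it has a zero, and this forces many linear dependencies among the derivatives. A count of angles then bounds the rank of the Jacobian. The same proof works in every degree $d$, and also when each polynomial satisfies the condition with only a $\delta$ fraction of the others. It bounds the algebraic rank by $O(d^6/\delta)$.
\end{abstract}

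\tableofcontents

\section{Introduction}\label{sec:intro}

This paper gives a new proof of a nonlinear Sylvester-Gallai theorem that arose in the study of polynomial identity testing (PIT). We begin with the history of the statement and then recall its connection to circuits.

\paragraph{Sylvester-Gallai type theorems:}
Consider finitely many hyperplanes through the origin of $\C^n$, such that the intersection of any two lies in a third. By a theorem of Kelly \cite{Kel86}, their equations span a space of dimension at most $3$. A robust version, in which only a $\delta$ fraction of the pairs containing each hyperplane are constrained, was proved in \cite{BDWY13,DSW14}.

Gupta \cite{Gup14} asked what happens for hypersurfaces of bounded degree. The intersection of two hypersurfaces can be reducible, so there are two natural hypotheses. In the \emph{radical} version the intersection lies in a single further hypersurface. In the more general \emph{product} version it lies in the union of the others. Shpilka \cite{Shp20} settled the radical version for quadratics, robust forms of his theorem followed in \cite{PS22,GOS22}, and Oliveira and Sengupta \cite{OS24} treated all degrees. The product version was proved for quadratics by Peleg and Shpilka \cite{PS20}, and for all degrees by Garg, Oliveira and Sengupta \cite{GOS25a}.

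\paragraph{Sylvester-Gallai type theorems and PIT:}
If three products of low degree polynomials add up to zero, then a common zero of factors from two of the products is a zero of some factor of the third. This is a colored form of the product condition. Bounds on the algebraic rank of such factors lead to deterministic identity tests for depth-$4$ circuits \cite{BMS13,Gup14}. This plan was carried out in \cite{PS21,GOS25b}, and for quadratic factors and any constant number of products in \cite{GOSSS26}.

\subsection{Our Result}

We prove the main theorem of \cite{PS20}, with an explicit constant. The polynomials need not be homogeneous.

\begin{theorem}\label{thm:main}
Let $Q_1,\ldots,Q_m\in\C[x_1,\ldots,x_n]$ be irreducible, pairwise linearly independent, and of degree at most $2$. Suppose that for all $i\ne j$ the product $\prod_{k\ne i,j}Q_k$ vanishes at every common zero of $Q_i$ and $Q_j$. Then $\dim\spn\{Q_1,\ldots,Q_m\}\le\binom{218}{2}$.
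\end{theorem}

Nothing in the proof is special to degree $2$, so we write it for the following statement. Call $j\ne i$ a \emph{partner} of $i$ if $\prod_{k\neq i,j}Q_k$ vanishes at every common zero of $Q_i$ and $Q_j$.

\begin{theorem}\label{thm:general}
Let $Q_1,\ldots,Q_m\in\C[x_1,\ldots,x_n]$ be nonconstant, pairwise coprime, and of degree at most $d$. Let $0<\delta\le1$, and suppose that every $i\in[m]$ has at least $\delta(m-1)$ partners. Then the algebraic rank $r$ of $Q_1,\ldots,Q_m$ satisfies
\[
r\le\frac{6d^2}{\delta}\binom{d+1}{2}^2,
\qquad\text{and}\qquad
\dim\spn\{Q_1,\ldots,Q_m\}\le\binom{r+d}{d}.
\]
\end{theorem}

Non-proportional irreducible polynomials are coprime. So Theorem~\ref{thm:main} is the case $d=2$, $\delta=1$, in which $r\le216$. The homogeneous formulation in \cite{PS20}, which also allows squares of linear forms, is covered as well. The case $\delta<1$ answers the robust problem posed at the end of \cite{PS20}. We are not aware of an earlier proof of that case, or of an earlier bound on $r$ that is polynomial in $d$.

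\subsection{Proof Idea}

A bound on the algebraic rank gives a bound on the linear dimension (Claim~\ref{cla:rank}). It is therefore enough to bound the span of the gradients of the $Q_i$ at one generic point.

Pass a generic plane through that point. Each $Q_i$ cuts out a plane curve $f_i=0$, and when the plane is translated the coefficients of $f_i$ change. Their gradients span a space $U_i$ that contains the gradient of $Q_i$. For quadratics $\dim U_i\le3$, whatever the rank of $Q_i$ is.

The curves cannot move independently of each other. If $f_i$ moves while $f_j$ stays still, then we expect one of their intersection points to move, and any third curve through that point must move with it. Hence $U_i,U_j,U_k$ are linearly dependent for many triples $i,j,k$. The same reasoning applies to any subspace of directions of translation, so there are many dependent triples in every quotient of $\sum_iU_i$.

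The rest is linear algebra. In a suitable quotient we can choose an inner product for which the orthogonal projections onto the subspaces add up to a scalar matrix. If the dimension were large, most pairs of subspaces would then be almost orthogonal. But every dependent triple contains a pair that is far from orthogonal.

\subsection{On the relation to earlier proofs}

The proof in \cite{PS20} classifies the ways in which a product of quadratics can lie in the radical of two others. It then goes through a long case analysis, using linear Sylvester-Gallai theorems and projections. The approach of \cite{GOS25a,GOS25b} has fewer cases but uses more machinery: the strong algebras of \cite{AH20,OS24}, bounds on the number of non-prime ideals, general quotients, and induction on the degree. We use none of these results. Apart from linear algebra, we need only textbook facts about derivations, plane curves and Jacobians, which are stated in Section~\ref{sec:prelim}.

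Several of our ideas come from elsewhere. Linearizing algebraic dependence with derivations is classical \cite{Ing71}, and Claim~\ref{cla:rank} is an instance of the faithful maps of \cite{BMS13}. Dvir, Garg, Oliveira and Solymosi \cite{DGOS18} differentiated incidence conditions to bound the degrees of freedom of point sets with many collinear triples. Scaling followed by a second moment count is the method of \cite{BDWY13,DSW14}. Our Section~\ref{sec:subspaces} is closest to the work of Dvir and Hu \cite{DH16}, who also put subspaces in isotropic position and pass to quotients. Their theorem needs one member of each triple to lie in the sum of the other two, which we do not have. Lemma~\ref{lem:isotropic} is known in various forms \cite{Bar98,For02,BCCT08,DH16}, and we include its proof by norm minimization in the style of Kempf and Ness \cite{KN79}. The new step is the passage from polynomials to subspaces, in Theorem~\ref{thm:structure} and Claim~\ref{cla:dependent}.

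\subsection{Organization}

Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:structure} proves the one geometric statement that we need. Section~\ref{sec:SG} deduces Theorem~\ref{thm:general} from it and from a theorem on subspaces, whose proof is in Section~\ref{sec:subspaces}. Section~\ref{sec:discussion} lists some questions.

\section{Preliminaries}\label{sec:prelim}

We write $[m]=\{1,\ldots,m\}$. The \emph{top form} of a nonzero polynomial is its homogeneous part of highest degree. Three subspaces are \emph{dependent} if their sum is not direct, that is, if $u+u'+u''=0$ for some vectors, one from each subspace and not all zero.

\subsection{Derivations}

A \emph{derivation} is an additive map $D:\C\to\C$ with $D(\alpha\beta)=\alpha D\beta+\beta D\alpha$. Complex linear combinations of derivations are derivations. We apply $D$ to polynomials and power series \emph{coefficient by coefficient}. Thus $Df=0$ means that $D$ kills all the coefficients of $f$.

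\begin{fact}[{See \cite[Chapter VIII, \S5]{Lan02}}]\label{fact:der}
\leavevmode
\begin{enumerate}
\item If $z_1,\ldots,z_n\in\C$ are algebraically independent over a subfield $K_0$, then there are derivations $D_1,\ldots,D_n$ that vanish on $K_0$ and satisfy $D_\ell z_\ell=1$ and $D_\ell z_{\ell'}=0$ for $\ell'\ne\ell$.
\item The kernel of a derivation is an algebraically closed subfield of $\C$.
\end{enumerate}
\end{fact}

For the first item, complete the $z_\ell$ to a transcendence basis and extend the partial derivatives to the algebraic extension $\C$. For the second, if $\alpha$ has minimal polynomial $P$ over the field $\ker D$, then $0=D(P(\alpha))=P'(\alpha)D\alpha$, so $D\alpha=0$.

\subsection{Plane Curves}

Let $g\in\C[x,y]$ be nonconstant. Each irreducible component of the curve $g=0$, closed up in $\PP^2$, has a normalization $\Gamma$, which is a compact Riemann surface. The points of $\Gamma$ are called \emph{branches}, and the image of a branch in $\PP^2$ is its \emph{center}.

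\begin{fact}[{See \cite[Chapters III and IV]{Wal50}}]\label{fact:curves}
Let $K\subseteq\C$ be an algebraically closed field with $g\in K[x,y]$.
\begin{enumerate}
\item (B\'ezout) If $h\in K[x,y]$ is coprime to $g$, then $g$ and $h$ have at most $\deg g\cdot\deg h$ common zeros, and all of them lie in $K^2$.
\item (Newton-Puiseux) A branch centered at a point of $K^2$ has a parametrization $\varphi(t)\in K[[t]]^2$. The order of any $f\in\C[x,y]$ at the branch is the order in $t$ of $f(\varphi(t))$.
\item A nonzero rational function on $\Gamma$ that has a zero also has a pole.
\end{enumerate}
\end{fact}

In the second item the coefficients lie in $K$ because the Puiseux series over $K$ already form an algebraically closed field. The curve may be singular or non-reduced.

\subsection{Algebraic Rank}

The \emph{algebraic rank} of $Q_1,\ldots,Q_m$ is the transcendence degree over $\C$ of the field they generate. By the Jacobian criterion (see \cite{BMS13}), it equals the maximal rank of the matrix $(\partial Q_i/\partial x_\ell)$ at a point of $\C^n$.

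\begin{claim}\label{cla:rank}
Polynomials $Q_1,\ldots,Q_m$ of degree at most $d$ and algebraic rank $r$ span a space of dimension at most $\binom{r+d}{d}$.
\end{claim}

\begin{proof}
Let $Q=(Q_1,\ldots,Q_m):\C^n\to\C^m$. Choose a point where the differential of $Q$ has its maximal rank $r$, and an $r$-dimensional affine subspace $L$ through this point on whose directions the differential is injective. By the constant rank theorem, $Q(L)$ contains $Q(B)$ for a small ball $B\subset\C^n$ around the point. So a linear combination of the $Q_i$ that vanishes on $L$ vanishes on $B$, and is zero. Thus restriction to $L$ embeds the span in the space of $r$-variate polynomials of degree at most $d$.
\end{proof}

\section{Structure theorem for curves through a common point}\label{sec:structure}

The next theorem says that if $f$ moves with velocity $s$ and $g$ stays still, then at one of their intersection points no third curve can stay still. The curves are allowed to be tangent.

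\begin{theorem}\label{thm:structure}
Let $f,g\in\C[x,y]$ be nonconstant polynomials with coprime top forms. Let $s\ne0$ be a polynomial coprime to $g$, with $\deg s<\deg f$. Then $f$ and $g$ have a common zero $p\in\C^2$ with the following property. If $h$ is coprime to $g$ and $h(p)=0$, then no derivation $D$ satisfies
\[
Df=s,\qquad Dg=0,\qquad Dh=0.
\]
\end{theorem}

\begin{proof}
Let $\Gamma$ be the normalization of a component of $g=0$. As $s$ and $f$ are coprime to $g$, the quotient $s/f$ is a nonzero rational function on $\Gamma$. It vanishes at every branch centered at infinity, since $\deg s<\deg f$ and the top form of $f$ is nonzero at the center. Such branches exist, so $s/f$ has a pole at some branch, whose center $p$ lies in $\C^2$. Necessarily $f(p)=g(p)=0$.

Suppose that $h$ and $D$ as in the statement exist, and let $K=\ker D$. This field is algebraically closed, and $g,h\in K[x,y]$. By Fact~\ref{fact:curves}, $p\in K^2$ and our branch has a parametrization $\varphi(t)\in K[[t]]^2$. Since $D$ kills the coefficients of $\varphi$,
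\[
s(\varphi(t))=(Df)(\varphi(t))=D\bigl(f(\varphi(t))\bigr).
\]
Applying $D$ to the coefficients of a power series cannot lower its order. Hence $s/f$ has no pole at this branch, a contradiction.
\end{proof}

\section{Sylvester-Gallai theorem for polynomials of bounded degree}\label{sec:SG}

In this section we reduce Theorem~\ref{thm:general} to a statement about subspaces. Let $\cI$ be a finite family of subsets of $\{0,\ldots,m\}$, each of size at least $3$. We call its members \emph{blocks}, and allow repetitions.

\begin{definition}
Given subspaces $W_0,\ldots,W_m$ of a vector space, we say that $j\ne i$ is \emph{tied} to $i$ if there is a block $I\ni i,j$ such that $W_i,W_j,W_k$ are dependent for every $k\in I\setminus\{i,j\}$.
\end{definition}

\begin{theorem}\label{thm:subspaces}
Let $\lambda,\Delta\geq1$ and $\gamma$ be real numbers. Suppose that any two indices lie together in at most $\lambda$ blocks, and that $U_0,\ldots,U_m\subseteq\C^n$ are subspaces of dimension at most $\Delta$. Suppose also that for every linear map $\pi:\C^n\to\C^N$ and every $i$ with $\pi U_i\ne0$, at least $\gamma$ indices are tied to $i$ with respect to $\pi U_0,\ldots,\pi U_m$. Then
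\[
\Bigl(1+\frac{\gamma}{6\lambda\Delta}\Bigr)\dim\sum_iU_i\;\le\;\sum_i\dim U_i .
\]
\end{theorem}

We prove this in Section~\ref{sec:subspaces}. Assuming it, we now prove Theorem~\ref{thm:general}.

\subsection{Restricting to a generic plane}

Let $F_i\in\C[x_0,\ldots,x_n]$ be the homogenization of $Q_i$, and put $F_0=x_0$. The forms $F_0,\ldots,F_m$ are pairwise coprime. If $j$ is a partner of $i$, then every common zero of $F_i$ and $F_j$ is a zero of a third form. Indeed, we can use $F_0$ if $x_0=0$, and the definition of a partner otherwise.

The common zeros of any two of the forms have codimension at least $2$ in $\PP^n$, so a general line avoids all of them. Let $\va,\vb\in\C^{n+1}$ span such a line. Then the binary forms $F_i(x\va+y\vb)$ are nonzero and pairwise coprime. Let $K_0$ be the field generated by the coefficients of the $F_i$ and the coordinates of $\va$ and $\vb$. It is countable, so there are $z_1,\ldots,z_n\in\C$ algebraically independent over it. Set $\vz=(1,z_1,\ldots,z_n)$ and
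\[
f_i(x,y)=F_i(\vz+x\va+y\vb),\qquad 0\le i\le m.
\]
The top form of $f_i$ is $F_i(x\va+y\vb)$, which has coefficients in $K_0$. The top forms are pairwise coprime, and hence so are the $f_i$.

For $p\in\C^2$ let $I_p=\{i: f_i(p)=0\}$. Our blocks are the sets $I_p$ of size at least $3$, one for each such point $p$. By B\'ezout's theorem, any two indices lie together in at most $\lambda=d^2$ blocks. If $j$ is a partner of $i$, then $I_p$ is a block for every common zero $p$ of $f_i$ and $f_j$.

\subsection{Bounding the rank}

Take $D_1,\ldots,D_n$ as in Fact~\ref{fact:der}. For $\alpha\in\C$ write $\nabla\alpha=(D_1\alpha,\ldots,D_n\alpha)\in\C^n$, and define
\[
U_i=\spn\{\nabla\alpha:\ \alpha\text{ is a coefficient of }f_i\}.
\]
The coefficients of the top form contribute nothing, so $\dim U_i\le\Delta=\binom{d+1}{2}$. All coefficients of $f_0$ lie in $K_0$, so $U_0=0$. For $i\geq1$ the constant term of $f_i$ is $Q_i(z_1,\ldots,z_n)$, so $U_i$ contains the gradient of $Q_i$ at $(z_1,\ldots,z_n)$. The minors of the Jacobian are polynomials over $K_0$, and therefore no nonzero minor vanishes at this point. It follows that
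\begin{equation}\label{eq:r}
r\le\dim\sum_iU_i .
\end{equation}

\begin{claim}\label{cla:dependent}
Let $\pi:\C^n\to\C^N$ be linear, and suppose that $\pi U_i\ne0$. Then all but at most $d-1$ of the partners of $i$ are tied to $i$ with respect to $\pi U_0,\ldots,\pi U_m$.
\end{claim}

\begin{proof}
Every linear functional $v$ on $\C^N$ defines a derivation $D^v\alpha=v(\pi\nabla\alpha)$. The polynomial $D^vf_k$ depends only on the restriction of $v$ to $\pi U_k$, and is zero exactly when this restriction is zero.

Fix $v$ that is nonzero on $\pi U_i$, and let $s=D^vf_i$. Then $s\ne0$ and $\deg s<\deg f_i\le d$. As the $f_j$ are pairwise coprime, at most $d-1$ of them share a factor with $s$. Let $j$ be a partner of $i$ with $f_j$ coprime to $s$, and let $p$ be the point that Theorem~\ref{thm:structure} gives for $f=f_i$ and $g=f_j$. Then $I_p$ is a block containing $i$ and $j$.

Let $k\in I_p\setminus\{i,j\}$. If the sum $\pi U_i+\pi U_j+\pi U_k$ were direct, some functional $w$ would agree with $v$ on $\pi U_i$ and vanish on $\pi U_j$ and $\pi U_k$. Then $D^wf_i=s$ and $D^wf_j=D^wf_k=0$, contrary to the choice of $p$. So $j$ is tied to $i$.
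\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Since $U_0=0$, Claim~\ref{cla:dependent} shows that Theorem~\ref{thm:subspaces} applies with $\gamma=\delta(m-1)-(d-1)$. As $\gamma\geq\delta m-d$ and $6\lambda\Delta\geq d$, we have $1+\gamma/(6\lambda\Delta)\ge\delta m/(6\lambda\Delta)$. Together with \eqref{eq:r} this gives
\[
\frac{\delta m}{6d^2\Delta}\cdot r\;\le\;\sum_i\dim U_i\;\le\;m\Delta .
\]
Hence $r\le6d^2\Delta^2/\delta$. The bound on the linear dimension is Claim~\ref{cla:rank}.
\end{proof}

\section{Proof of Theorem~\ref{thm:subspaces}}\label{sec:subspaces}

We first prove the standard lemma on isotropic position, and then count angles. We use the usual Hermitian inner product on $\C^N$.

\subsection{Isotropic position}

\begin{lemma}\label{lem:isotropic}
Let $W_0,\ldots,W_m\subseteq\C^N$ be subspaces, and let $\rho=\frac1N\sum_i\dim W_i$. Suppose that
\begin{equation}\label{eq:stable}
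\sum_i\dim(W_i\cap E)<\rho\dim E\qquad\text{for every subspace }0\ne E\subsetneq\C^N.
\end{equation}
Then there is an invertible matrix $A$ such that the orthogonal projections $P_i$ onto $AW_i$ satisfy $\sum_iP_i=\rho\,\mathrm{Id}$.
\end{lemma}

\begin{proof}
Discard the zero subspaces, and let the columns of $B_i$ be a basis of $W_i$. On matrices with $|\det A|=1$ consider
\[
\Phi(A)=\sum_i\log\det\bigl((AB_i)^*AB_i\bigr).
\]
Suppose that $A$ minimizes $\Phi$. Put $C_i=AB_i$, so that $P_i=C_i(C_i^*C_i)^{-1}C_i^*$. For a Hermitian matrix $X$ of trace zero, the derivative of $\Phi(e^{\varepsilon X}A)$ at $\varepsilon=0$ is $2\tr(X\sum_iP_i)$, and it must vanish. Hence $\sum_iP_i$ is a scalar matrix, and its trace shows that the scalar is $\rho$.

It remains to see that the minimum is attained. Take a minimizing sequence $A_\nu$. Multiplying on the left by a unitary matrix does not change $\Phi$. By the singular value decomposition we may thus assume that $A_\nu=\diag(e^{\mu_1},\ldots,e^{\mu_N})\,T_\nu$, where $T_\nu$ is unitary and the reals $\mu_1\ge\cdots\ge\mu_N$ depend on $\nu$ and add up to $0$. Passing to a subsequence, $T_\nu\to T$.

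Let $E_q$ be the kernel of the first $q$ rows of $T$, so $\dim E_q=N-q$. Let $J_i\subseteq[N]$ index the rows of $TB_i$ that are not spanned by the rows above them. Then $|J_i\cap[q]|=\dim W_i-\dim(W_i\cap E_q)$. Put
\[
c_q=\sum_i|J_i\cap[q]|-\rho q=\rho\dim E_q-\sum_i\dim(W_i\cap E_q).
\]
We have $c_0=c_N=0$, and $c_q>0$ for $0<q<N$ by \eqref{eq:stable}. The minor of $T_\nu B_i$ on the rows $J_i$ tends to a nonzero limit. Keeping only this minor in the Cauchy-Binet formula, we get for large $\nu$
\[
\tfrac12\Phi(A_\nu)+O(1)\;\ge\;\sum_i\sum_{q\in J_i}\mu_q
\;=\;\sum_{q=1}^N(c_q-c_{q-1}+\rho)\mu_q
\;=\;\sum_{q=1}^{N-1}c_q(\mu_q-\mu_{q+1}).
\]
The left side is bounded above, so the gaps $\mu_q-\mu_{q+1}$ are bounded, and hence so are the $\mu_q$. A subsequence of $A_\nu$ therefore converges, and its limit minimizes $\Phi$.
\end{proof}

\subsection{Counting angles}

\begin{proof}[Proof of Theorem~\ref{thm:subspaces}]
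Let $V=\sum_iU_i$, which we may assume is nonzero. Consider the linear maps $\pi:\C^n\to\C^N$ with $N\ge1$ and $\pi V=\C^N$. Call $\frac1N\sum_i\dim\pi U_i$ the \emph{density} of $\pi$. Choose $\pi$ of least density $\rho$, and subject to this with $N$ least. Write $W_i=\pi U_i$. Comparing with a map that is injective on $V$ gives $\rho\dim V\le\sum_i\dim U_i$. So it suffices to prove that
\begin{equation}\label{eq:goal}
\rho-1\ge\frac{\gamma}{6\lambda\Delta}.
\end{equation}

For $0\ne E\subsetneq\C^N$, composing $\pi$ with the quotient by $E$ strictly increases the density. That is,
\[
\rho N-\sum_i\dim(W_i\cap E)>\rho(N-\dim E),
\]
which is \eqref{eq:stable}. After replacing $\pi$ by $A\pi$ as in Lemma~\ref{lem:isotropic}, the orthogonal projections $P_i$ onto the $W_i$ satisfy $\sum_iP_i=\rho\,\mathrm{Id}$. Let $\tau_{ij}=\tr(P_iP_j)$, the squared Frobenius norm of $P_iP_j$. Let $M\geq1$ be the number of nonzero $W_i$. Summing over ordered pairs, and using $\rho\ge1$ and $\rho N\le\Delta M$,
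\begin{equation}\label{eq:upper}
\sum_{i\ne j}\tau_{ij}=\rho^2N-\rho N\le(\rho-1)\Delta M .
\end{equation}

On the other hand, if $W_i,W_j,W_k$ are dependent then
\begin{equation}\label{eq:triple}
\tau_{ij}+\tau_{ik}+\tau_{jk}\ge\tfrac12 .
\end{equation}
To see this, take a nontrivial relation $u_i+u_j+u_k=0$, in which, say, $u_i$ is the longest vector. Then
\[
\|u_i\|^2\le|\langle u_i,u_j\rangle|+|\langle u_i,u_k\rangle|\le\bigl(\sqrt{\tau_{ij}}+\sqrt{\tau_{ik}}\bigr)\|u_i\|^2,
\]
and so $\tau_{ij}+\tau_{ik}\ge\frac12$.

There are at least $\gamma M$ ordered pairs $(i,j)$ with $j$ tied to $i$. For each of them take a block $I$ that witnesses the tie, and average \eqref{eq:triple} over $k\in I\setminus\{i,j\}$. Adding these inequalities, and using that all $\tau_{ij}$ are nonnegative, we get
\[
\frac{\gamma M}{2}
\le\sum_{I\in\cI}\frac1{|I|-2}\sum_{\substack{i,j,k\in I\\ \text{distinct}}}(\tau_{ij}+\tau_{ik}+\tau_{jk})
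=3\sum_{I\in\cI}\sum_{\substack{i,j\in I\\ i\ne j}}\tau_{ij}
\le3\lambda\sum_{i\ne j}\tau_{ij}.
\]
Together with \eqref{eq:upper}, this proves \eqref{eq:goal}.
\end{proof}

\section{Conclusions and future research}\label{sec:discussion}

We have proved the theorem of \cite{PS20}, and its robust extension to all degrees, by bounding the algebraic rank directly. Peleg and Shpilka had asked whether working with this rank could simplify their argument.

We did not optimize the constants. Unions of configurations in disjoint sets of variables show that the factor $1/\delta$ in the bound on $r$ is needed. We do not know the right dependence on $d$.

Theorem~\ref{thm:general} applies to a three-colored configuration in which no color takes up more than a $1-\delta$ fraction of the polynomials. It does not give the full colored theorems of \cite{PS21,GOS25b}, because the members of a very large color class may have few partners. It would be interesting to know whether a weighted version of Theorem~\ref{thm:subspaces} covers that case, and whether the method extends to identities with more than three products.

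\begin{thebibliography}{GOSSS26}
\small

\bibitem[AH20]{AH20} T.~Ananyan and M.~Hochster. Small subalgebras of polynomial rings and Stillman's conjecture. \emph{J. Amer. Math. Soc.} 33, 2020.

\bibitem[Bar98]{Bar98} F.~Barthe. On a reverse form of the Brascamp-Lieb inequality. \emph{Invent. Math.} 134, 1998.

\bibitem[BCCT08]{BCCT08} J.~Bennett, A.~Carbery, M.~Christ and T.~Tao. The Brascamp-Lieb inequalities: finiteness, structure and extremals. \emph{Geom. Funct. Anal.} 17, 2008.

\bibitem[BDWY13]{BDWY13} B.~Barak, Z.~Dvir, A.~Wigderson and A.~Yehudayoff. Fractional Sylvester-Gallai theorems. \emph{Proc. Natl. Acad. Sci.} 110, 2013.

\bibitem[BMS13]{BMS13} M.~Beecken, J.~Mittmann and N.~Saxena. Algebraic independence and blackbox identity testing. \emph{Inform. and Comput.} 222, 2013.

\bibitem[DGOS18]{DGOS18} Z.~Dvir, A.~Garg, R.~Oliveira and J.~Solymosi. Rank bounds for design matrices with block entries and geometric applications. \emph{Discrete Analysis} 2018:5.

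\bibitem[DH16]{DH16} Z.~Dvir and G.~Hu. Sylvester-Gallai for arrangements of subspaces. \emph{Discrete Comput. Geom.} 56, 2016. arXiv:1412.0795.

\bibitem[DSW14]{DSW14} Z.~Dvir, S.~Saraf and A.~Wigderson. Improved rank bounds for design matrices and a new proof of Kelly's theorem. \emph{Forum Math. Sigma} 2, 2014.

\bibitem[For02]{For02} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65, 2002.

\bibitem[GOS22]{GOS22} A.~Garg, R.~Oliveira and A.~K.~Sengupta. Robust radical Sylvester-Gallai theorem for quadratics. \emph{SoCG} 2022. arXiv:2203.05532.

\bibitem[GOS25a]{GOS25a} A.~Garg, R.~Oliveira and A.~K.~Sengupta. Uniform bounds on product Sylvester-Gallai configurations. \emph{SoCG} 2025. ECCC TR25-037.

\bibitem[GOS25b]{GOS25b} A.~Garg, R.~Oliveira and A.~K.~Sengupta. Rank bounds and PIT for $\Sigma^3\Pi\Sigma\Pi^d$ circuits via a non-linear Edelstein-Kelly theorem. \emph{FOCS} 2025. arXiv:2504.14729.

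\bibitem[GOSSS26]{GOSSS26} A.~Garg, R.~Oliveira, A.~K.~Sengupta, N.~Shalmon and A.~Shpilka. Rank bounds and polynomial-time PIT for $\Sigma^k\Pi\Sigma\Pi^2$ circuits. \emph{CCC} 2026. ECCC TR26-084.

\bibitem[Gup14]{Gup14} A.~Gupta. Algebraic geometric techniques for depth-4 PIT \& Sylvester-Gallai conjectures for varieties. ECCC TR14-130, 2014.

\bibitem[Ing71]{Ing71} A.~W.~Ingleton. Representation of matroids. In \emph{Combinatorial Mathematics and its Applications}, Academic Press, 1971.

\bibitem[Kel86]{Kel86} L.~M.~Kelly. A resolution of the Sylvester-Gallai problem of J.-P.~Serre. \emph{Discrete Comput. Geom.} 1, 1986.

\bibitem[KN79]{KN79} G.~Kempf and L.~Ness. The length of vectors in representation spaces. In \emph{Algebraic Geometry}, Lecture Notes in Math. 732, 1979.

\bibitem[Lan02]{Lan02} S.~Lang. \emph{Algebra}, revised third edition. Springer, 2002.

\bibitem[OS24]{OS24} R.~Oliveira and A.~K.~Sengupta. Strong algebras and radical Sylvester-Gallai configurations. \emph{STOC} 2024. arXiv:2310.03993.

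\bibitem[PS20]{PS20} S.~Peleg and A.~Shpilka. A generalized Sylvester-Gallai type theorem for quadratic polynomials. \emph{CCC} 2020. arXiv:2003.05152.

\bibitem[PS21]{PS21} S.~Peleg and A.~Shpilka. Polynomial time deterministic identity testing algorithm for $\Sigma^{[3]}\Pi\Sigma\Pi^{[2]}$ circuits via Edelstein-Kelly type theorem for quadratic polynomials. \emph{STOC} 2021.

\bibitem[PS22]{PS22} S.~Peleg and A.~Shpilka. Robust Sylvester-Gallai type theorem for quadratic polynomials. \emph{SoCG} 2022. arXiv:2202.04932.

\bibitem[Shp20]{Shp20} A.~Shpilka. Sylvester-Gallai type theorems for quadratic polynomials. \emph{Discrete Analysis} 2020:13.

\bibitem[Wal50]{Wal50} R.~J.~Walker. \emph{Algebraic Curves}. Princeton University Press, 1950.

\end{thebibliography}
\end{document}
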